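\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\longrightarrow}

\title[Domination by projective varieties]{Weight decompositions and the domination of simply connected manifolds by projective varieties}
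\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed manifold that receives a map of non-zero degree from a compact K\"ahler manifold is formal. We prove a converse for simply connected manifolds of even dimension whose cohomology has a weight decomposition with no relations up to half of the top weight. Formality turns out to be the only obstruction when the cup-length is at most three. All $(k-1)$-connected manifolds of dimension $2m$ are dominated by smooth projective varieties if and only if $m\leq 2k-1$. In particular, every simply connected $6$-manifold is dominated by a simply connected projective threefold. We also show that products of surfaces do not suffice in dimension six, which completes the answer to a question of Crowley and L\"oh.
\end{abstract}

\maketitle

\section{Introduction}
A closed oriented manifold $X$ \textit{dominates} another one $M$ of the same dimension if there is a continuous map $X\to M$ of non-zero degree. Every closed oriented manifold of even dimension is dominated by a symplectic manifold \cite{FP}. The K\"ahler case is different: Carlson and Toledo \cite{CT} used harmonic maps to show that many locally symmetric spaces are not dominated by any compact K\"ahler manifold. Their obstruction comes from the fundamental group, and it leaves the following problem untouched:
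\begin{quotation}
{\small Which simply connected closed manifolds of even dimension are dominated by a compact K\"ahler manifold, or by a smooth projective variety?}
\end{quotation}

In dimension four all of them are, since Kotschick and L\"oh \cite{KL} dominate them by products of two surfaces (see also \cite{Neo}). In the opposite direction, Milivojevi\'c, Stelzig and Zoller \cite{MSZ} proved that a manifold dominated by a formal one is formal. Together with the theorem of Deligne, Griffiths, Morgan and Sullivan \cite{DGMS}, this gives counterexamples in all even dimensions from eight on. It says nothing in dimension six, where every simply connected manifold is formal, although many have cohomology rings that no K\"ahler manifold can have \cite{OV}. To our knowledge, this case was open, and no converse to the formality obstruction was known above dimension four.

A closely related question concerns the semi-norm on homology that Gromov defines using products of surfaces ($\S$5.34 of \cite{Gr}). In $\S$2 of \cite{CL}, Crowley and L\"oh ask:
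\begin{quotation}
{\small ``Does the surface semi-norm vanish on homology classes (of non-zero degree) of simply-connected spaces?''}
\end{quotation}
They prove that it does in degrees two and four. A negative answer in even degrees at least eight follows from \cite{MSZ}, so degree six is again the missing case.

Our approach shares a theme with the work of Chataur and Cirici \cite{ChCi} and of Cirici and Guill\'en \cite{CG}. There, Hodge theory splits the algebraic model of a projective variety, and so turns homotopical questions into questions about an algebra graded by degree and weight. Our construction goes in the opposite direction. We start from an algebra graded by degree and weight, with weights bounded by degrees as for a projective variety, and we construct a variety whose cohomology contains it. The splitting, which we only need in its pure form, then converts this inclusion into a continuous map.

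\medskip

The paper is organized as follows. Section \ref{S2} collects what we need from rational homotopy theory, and reduces the domination of a formal simply connected manifold to a problem on cohomology algebras.

Section \ref{S3} contains the construction. In Theorem \ref{relations} we show that the relations of any Poincar\'e duality algebra with generators of degree at least two can be imposed on a simply connected projective variety, as long as they lie above the middle degree. Weights allow us to move the middle. The outcome is Theorem \ref{main}: a formal simply connected manifold of even dimension is dominated by a smooth projective variety if its cohomology has a weight decomposition with top weight $2\mu\geq4$ and no relations of weight at most $\mu$.

The remaining sections treat the two questions above. In Section \ref{S4} we prove that a simply connected manifold of even dimension and cup-length at most three is dominated by a K\"ahler manifold if and only if it is formal (Theorem \ref{cup}). We also determine all pairs $(k,m)$ such that every $(k-1)$-connected $2m$-manifold is so dominated (Corollary \ref{range}). This includes all simply connected $6$-manifolds. In Section \ref{S5} we show that a general simply connected $6$-manifold with $b_2\geq50$ is not dominated by a product of surfaces (Theorem \ref{surfaces}), so the answer to the question of Crowley and L\"oh is negative in degree six. We do not decide whether formality suffices for K\"ahler domination when the cup-length is four or more and there are relations of low weight.

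\section{Domination and Rational Homotopy Types}\label{S2}
In this section we state the known results on formality that will be used, and explain how to pass from morphisms of cohomology algebras to maps of non-zero degree.

\subsection{Conventions}
Manifolds are smooth, closed, connected and oriented, and varieties are defined over $\CC$. Cohomology has rational coefficients unless we say otherwise. We write $\Lambda U$ for the free graded commutative algebra on a graded vector space $U$, and $A^+$ for the positive degree part of a graded algebra $A$. The \textit{cup-length} of a manifold is the largest $l$ such that $(H^+)^l\neq0$. By Poincar\'e duality, a map of non-zero degree is injective in cohomology.

\subsection{Formality}
A space $X$ is \textit{formal} if its algebra $\mathcal{A}_{pl}(X)$ of rational piecewise linear forms is connected to $H^*(X)$ by quasi-isomorphisms of commutative differential graded algebras. We will use the following facts.

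\begin{enumerate}[(F1)]
\item Compact K\"ahler manifolds are formal (\cite{DGMS}; see \cite{Su,HS} for the descent to $\QQ$).
\item A manifold dominated by a formal manifold is formal \cite{MSZ}.
\item A simply connected $2m$-manifold is formal if all the generators of degree less than $m$ of its minimal model are closed. This is a special case of the criterion of Fern\'andez and Mu\~noz \cite{FM}.
\item For $k\geq2$ and every $n\geq 4k-1$ there is a non-formal $(k-1)$-connected $n$-manifold \cite{DR}.
\item If $K$ is a formal simply connected finite complex and $M\to K$ is a rational homotopy equivalence from a simply connected finite complex, then there is a rational homotopy equivalence $K\to M$. Indeed, the minimal model of $K$ has positive weights, so $K$ is universal by Theorem A of \cite{BMSS}.
\end{enumerate}

\subsection{Realization of morphisms}
The next statement is well known in various forms. We include a proof because $X$ need not be simply connected.

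\begin{prop}\label{realize}
Let $M$ be a formal simply connected $2m$-manifold and $X$ a compact K\"ahler manifold of complex dimension $m$. If there is a morphism of graded algebras $H^*(M)\to H^*(X)$ which is non-zero in degree $2m$, then $X$ dominates $M$.
\end{prop}
\begin{proof}
Let $\Mm$ be the minimal model of $M$. By (F1), the composite $\Mm\to H^*(M)\to H^*(X)$ lifts up to homotopy to a morphism $\Mm\to\mathcal{A}_{pl}(X)$. This corresponds to a map $X\to M_\QQ$ to the rationalization of $M$, which is non-zero on $H^{2m}$ (see $\S$17 of \cite{FHT}).

Attach finitely many $2$-cells to $M\vee X$ to obtain a simply connected complex $K$, and extend the given maps to $r:K\to M_\QQ$. Then $r$ splits the map $\pi_*(M)\otimes\QQ\to\pi_*(K)\otimes\QQ$. If $j$ is the least degree with $H_j(K,M;\QQ)\neq0$, the rational Hurewicz theorem gives
$$H_j(K,M;\QQ)\cong\Ker\big(r_*:\pi_j(K)\to\pi_j(M_\QQ)\big)\otimes\QQ.$$
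Attach $(j+1)$-cells along elements of this kernel that form a rational basis. The map $r$ extends, the group $H_j(K,M;\QQ)$ becomes zero, and the other relative rational homology groups do not change. After finitely many steps, $M\to K$ is a rational homotopy equivalence. The map $X\to K$ is non-zero on $H^{2m}$, because $X\to M_\QQ$ factors through it. We conclude by composing with the equivalence $K\to M$ of (F5).
\end{proof}

\section{Hodge Classes and Weight Decompositions}\label{S3}
In this section we construct the dominating varieties. We first encode a linear form by an algebraic cycle on a product of quotients of abelian varieties. We then replace the cycle by a smooth variety. Finally, we use weights to split off a torus and lower the dimension.

\subsection{Notation}
Let $U$ be a finite-dimensional graded vector space concentrated in degrees $\geq2$. Fix $\mu\geq2$ and a linear form $\Psi:(\Lambda U)^{2\mu}\to\QQ$, extended by zero in other degrees. Its \textit{annihilator} is the graded ideal
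$$\Ann(\Psi):=\{r\in\Lambda U\ ;\ \Psi(ry)=0\text{ for all }y\in\Lambda U\}.$$

Let $E=\CC/\ZZ[\sqrt{-1}]$. Denote by $z_1,\dots,z_d$ the coordinates of $E^d$, and by $a_i,b_i\in H^1(E^d)$ the classes with $[dz_i]=a_i+\sqrt{-1}\,b_i$.

\subsection{Building blocks}
The following varieties are birational to the Calabi--Yau varieties of Cynk and Hulek \cite{CH}. For $d=2$ one may take a Kummer surface.

\begin{lem}\label{block}
For every $d\geq2$ there are smooth projective varieties $S$ and $\wt S$ of dimension $d$, a birational morphism $p:\wt S\to E^d$, a surjective morphism $q:\wt S\to S$, a class $e\in H^d(S)$ and an ample class $h\in H^2(S)$ such that $S$ is simply connected and
$$q^*e=p^*(a_1\cdots a_d),\qquad e\cdot h=0.$$
\end{lem}
\begin{proof}
Let $G\subset\{\pm1\}^d$ be the group of even sign changes and let $Q=E^d/G$. Let $\Delta\subset E^d$ be the union of the hypersurfaces $\{z_i=c\}$, where $2c=0$. The group $G$ acts freely outside $\Delta$. The finite map $Q\to E^d/\{\pm1\}^d=(\PP^1)^d$ shows that the image of $\Delta$ is the support of an ample Cartier divisor $\Delta'$ on $Q$.

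Let $\pi:S\to Q$ be a resolution obtained by blowing up centres over the singular locus. There is an exceptional divisor $D$ such that $k\pi^*\Delta'-D$ is ample for large $k$. Let $h$ be its class. The class $a_1\cdots a_d$ lies in $H^d(E^d)^G=H^d(Q)$, and we let $e$ be its pull-back to $S$. Let $\wt S$ be a resolution of the main component of $E^d\times_QS$, with projections $p$ and $q$.

The class $q^*h$ is a combination of prime divisors $Z$ with $p(Z)\subset\Delta$. Each $p(Z)$ lies in a hypersurface $\{z_i=c\}$, on which $a_i$ vanishes. Hence $p^*(a_1\cdots a_d)\cdot[Z]=0$. This gives $q^*(eh)=0$, and so $eh=0$.

We have $Q=\CC^d/\Gamma$ with $\Gamma=\ZZ[\sqrt{-1}]^d\rtimes G$. A translation $t$ in the $i$-th coordinate equals $(ts)s$, where $s\in G$ changes the sign of that coordinate, and both $ts$ and $s$ have fixed points. So $\Gamma$ is generated by elements with fixed points, and $Q$ is simply connected by \cite{Ar}. Resolving quotient singularities does not change the fundamental group (Theorem 7.8 of \cite{Ko}).
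\end{proof}

\subsection{A Hodge class with prescribed annihilator}

\begin{prop}\label{ambient}
There are a simply connected smooth projective variety $B$ of dimension $g>2\mu$, a morphism of graded algebras $\iota:\Lambda U\to H^*(B)$, an ample class $h$, and a class $\gamma\in H^{2g-2\mu}(B)$ of an algebraic cycle with rational coefficients, such that for homogeneous $r\in\Lambda U$:
\begin{enumerate}[(1)]
\item $\iota(r)\cdot h^{g-\mu}=0$ if $|r|>\mu$;
\item $\iota(r)\cdot\gamma=0$ if $r\in\Ann(\Psi)$;
\item $\int_B\iota(r)\cdot\gamma=\Psi(r)$ if $|r|=2\mu$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $U^2\neq0$, by adding a generator of degree $2$ and composing $\Psi$ with the morphism that sends it to zero. Choose a homogeneous basis of $U$. To each basis element $u$ attach one set of $|u|$ indices if $|u|$ is odd, and $2\mu$ such sets if $|u|$ is even. Call these disjoint sets \textit{blocks}, and let $g\geq4\mu$ be the total number of indices. For a block $\beta$ put $a_\beta=\prod_{i\in\beta}a_i\in H^*(E^g)$. Let $W=\langle a_1,\dots,a_g\rangle$ and define
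$$\iota_0:\Lambda U\lra\Lambda W\subset H^*(E^g),\qquad\iota_0(u)=\sum_{\beta\text{ attached to }u}a_\beta.$$

We first construct a linear map $\rho:\Lambda W\to\Lambda U$ of degree zero such that $\rho(1)=1$ and
\begin{equation}\label{retraction}
\rho(\iota_0(r)\,y)=r\,\rho(y)\qquad\text{whenever }|r|+|y|\leq2\mu.
\end{equation}
By taking tensor products, it suffices to treat a single generator $u$ and the case $r=u$. Let $\rho$ vanish on all monomials that are not products of entire blocks. If $|u|$ is odd, put $\rho(a_\beta)=u$. If $|u|$ is even, put
$$\rho\Big(\prod_{\beta\in J}a_\beta\Big)=\frac{(2\mu-|J|)!}{(2\mu)!}\,u^{|J|}$$
for every set $J$ of blocks. Multiplication of $\prod_{\beta\in J}a_\beta$ by $\iota_0(u)$ gives $2\mu-|J|$ products of $|J|+1$ blocks. Multiplication of a monomial containing an incomplete block gives only monomials of the same kind. This proves (\ref{retraction}) for even $|u|$, and the odd case is immediate.

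The form $\Psi\rho$ does not respect Hodge types, so we average it. For $t\in\RR$ let $\tau_t:H^*(E^g;\RR)\to\Lambda W\otimes\RR$ be the morphism of algebras with $\tau_t(a_i)=\cos(t)\,a_i$ and $\tau_t(b_i)=\sin(t)\,a_i$. For $y\in H^{2\mu}(E^g)$ define
$$\lambda(y):=\frac1{2\pi}\int_0^{2\pi}\Psi\rho\,\tau_t(y)\,dt.$$
The form $\lambda$ is rational, because the mean of every monomial in $\cos(t)$ and $\sin(t)$ is rational. On $H^{j,l}$ we have $\tau_t=e^{\sqrt{-1}(j-l)t}\tau_0$, so $\lambda$ vanishes on $H^{j,l}$ for $j\neq l$. Hence $\lambda(y)=\int_{E^g}y\,\gamma_0$ for a Hodge class $\gamma_0$. The space $H^{1,1}(E^g)$ is defined over $\QQ(\sqrt{-1})$ and stable under conjugation, so it is spanned by rational classes. It also generates $\bigoplus_jH^{j,j}$. Thus $\gamma_0$ is a polynomial in divisor classes.

If $|r|=j\leq2\mu$, then $\tau_t\iota_0(r)=\cos^j(t)\,\iota_0(r)$. By (\ref{retraction}), for $y\in H^{2\mu-j}(E^g)$ we get
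\begin{equation}\label{mean}
\lambda(\iota_0(r)\,y)=\frac1{2\pi}\int_0^{2\pi}\cos^j(t)\,\Psi\big(r\cdot\rho\tau_t(y)\big)\,dt.
\end{equation}
This vanishes if $r\in\Ann(\Psi)$. For $j=2\mu$ and $y=1$ it equals $c\,\Psi(r)$, where $c>0$ is the mean of $\cos^{2\mu}(t)$.

Now apply Lemma \ref{block} to each block $\beta$. Let $B=\prod S_\beta$ and $\wt B=\prod\wt S_\beta$, with product maps $p:\wt B\to E^g$ and $q:\wt B\to B$. Put
$$h=\sum_\beta h_\beta,\qquad\iota(u)=\sum_{\beta\text{ attached to }u}e_\beta,\qquad\gamma=c^{-1}q_*p^*\gamma_0.$$
Then $\gamma$ is algebraic and $q^*\iota=p^*\iota_0$. The projection formula gives
$$\int_B\iota(r)\,y\,\gamma=c^{-1}\lambda\big(\iota_0(r)\cdot p_*q^*y\big)$$
for $y\in H^{2\mu-j}(B)$. Since $p_*q^*1=1$, assertions (2) and (3) follow from (\ref{mean}) and Poincar\'e duality.

Lastly, $e_\beta^2=0$, since $q^*$ is injective. So if $|r|=j$, then $\iota(r)$ is a combination of products $e_J=\prod_{\beta\in J}e_\beta$ of total degree $j$. As $e_\beta h_\beta=0$, we have $e_J\,h^{g-\mu}=e_J\,(\sum_{\beta\notin J}h_\beta)^{g-\mu}$. The last factor comes from a variety of dimension $g-j$, so it vanishes for $j>\mu$. This proves (1).
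\end{proof}

\subsection{Relations above the middle degree}
Representing cycles by characteristic classes of very ample bundles is a classical device (see \cite{Kl}). It introduces error terms that are powers of $h$, and these are harmless by (1) of Proposition \ref{ambient}.

\begin{teo}\label{relations}
There are a simply connected smooth projective variety $X$ of dimension $\mu$, a morphism of graded algebras $\varphi:\Lambda U\to H^*(X)$ and a rational number $c\neq0$ such that:
\begin{enumerate}[(1)]
\item $\varphi(r)=0$ for every homogeneous $r\in\Ann(\Psi)$ with $|r|>\mu$;
\item $\int_X\varphi(r)=c\,\Psi(r)$ for every $r$ of degree $2\mu$.
\end{enumerate}
\end{teo}
\begin{proof}
Take $B$, $\iota$, $h$ and $\gamma$ as in Proposition \ref{ambient}. Put $d=g-\mu$, and note that $\gamma^2=0$ because $2d>g$. Let $L$ be an ample line bundle with class $h$.

The Chern character identifies $K^0(B)\otimes\QQ$ with the rational Chow ring (Example 15.2.16 of \cite{Fu}). So there are vector bundles $\Ff_1$ and $\Ff_2$ with $\ch(\Ff_1)-\ch(\Ff_2)=n\gamma$ for some integer $n>0$. Choose a surjection $(L^{-k})^{\oplus N}\to\Ff_2$ with $N\geq2$, and let $\Ff_3$ be its kernel. The bundle $\Gg=(\Ff_1\oplus\Ff_3)\otimes L^{k+t}$ has rank $N$ and satisfies
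$$\ch(\Gg)=Ne^{th}+n\,e^{(k+t)h}\gamma.$$
Let $\pi:Y\to B$ be the bundle of rank one quotients of $\Gg$. Fix $t$ so large that $\mathcal{O}_Y(1)$ is very ample, and denote its class by $\xi$. The Segre classes $s_j=\pi_*(\xi^{N-1+j})$ are given by
$$\sum_{j\geq0}s_j=\exp\Big(\sum_{j\geq1}(j-1)!\,\ch_j(\Gg)\Big)=(1-th)^{-N}\Big(1+n\sum_{i\geq0}\frac{(d+i-1)!}{i!}(k+t)^ih^i\gamma\Big).$$
Therefore $s_{d+i}=c'_i\,h^{d+i}+c_i\,h^i\gamma$ for some rational numbers $c_i$ and $c'_i$, with $c_0=n(d-1)!\neq0$.

Let $X\subset Y$ be a smooth intersection of $N-1+d$ general hyperplane sections. It has dimension $\mu\geq2$. By the Lefschetz hyperplane theorem, $X$ is simply connected and $H^l(Y)\cong H^l(X)$ for $l<\mu$. Define $\varphi(r)=\pi^*\iota(r)|_X$. If $|r|>\mu$ and $y\in H^*(B)$, then (1) of Proposition \ref{ambient} gives
\begin{equation}\label{pairing}
\int_X\varphi(r)\,\pi^*(y)\,\xi^i=\int_B\iota(r)\,y\,s_{d+i}=c_i\int_B\iota(r)\,y\,h^i\gamma.
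\end{equation}
Taking $y=1$ and $i=0$ proves (2). If $r\in\Ann(\Psi)$, the right side of (\ref{pairing}) vanishes. Since $2\mu-|r|<\mu$, the space $H^{2\mu-|r|}(X)$ is spanned by classes $\pi^*(y)\xi^i$. Hence $\varphi(r)=0$ by Poincar\'e duality.
\end{proof}

\subsection{Weight decompositions}
Theorem \ref{relations} gives no control on relations of low degree. We deal with these by means of a second grading.

\begin{defi}
Let $M$ be a simply connected $2m$-manifold and $A=H^*(M)$. A \textit{weight decomposition} of $A$ is a family of decompositions $A^k=\bigoplus_wA^k_w$ such that $A^k_w\cdot A^{k'}_{w'}\subset A^{k+k'}_{w+w'}$, with $A^0=A^0_0$ and with $2\leq w\leq k$ whenever $k>0$ and $A^k_w\neq0$. Its \textit{top weight} is the weight of the line $A^{2m}$.

Choose a bigraded complement $V$ of $(A^+)^2$ in $A^+$. The elements of the bigraded ideal $I=\Ker(\Lambda V\to A)$ are called \textit{relations}. Note that $I\subset\Lambda^{\geq2}V$.
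\end{defi}

The next proof moves the difference between degree and weight into the cohomology of a torus. A related first-order device is the ``dot algebra'' of Costoya, Mu\~noz and Viruel \cite{CMV}.

\begin{teo}\label{main}
Let $M$ be a formal simply connected $2m$-manifold. Assume that $H^*(M)$ has a weight decomposition with top weight $2\mu\geq4$ and no non-zero relations of weight $\leq\mu$. Then $M$ is dominated by $E^{m-\mu}\times X$, where $X$ is a simply connected smooth projective variety of dimension $\mu$.
\end{teo}
\begin{proof}
Put $\nu=m-\mu$, and let $\omega$ generate $A^{2m}$. Write $H^*(E^\nu)=\Lambda P$, where $P$ has a basis $p_1,\dots,p_{2\nu}$ in degree $1$. Let $P'$ have a basis $p'_1,\dots,p'_{2\nu}$ in degree $-1$. The element
$$\theta=\sum_ip_i\,p'_i\in\Lambda P\otimes\Lambda P'$$
is central of degree zero, and $\theta^{2\nu}=\pm(2\nu)!\,p_1\cdots p_{2\nu}\,p'_1\cdots p'_{2\nu}$.

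Consider the graded vector space
$$U:=\bigoplus_{k,w}\Lambda^{k-w}P'\otimes V^k_w\subset\Lambda P'\otimes A.$$
The summand indexed by $(k,w)$ has degree $w\geq2$. The inclusion extends to a morphism of graded algebras $\sigma:\Lambda U\to\Lambda P'\otimes A$. For $y\in(\Lambda U)^{2\mu}$, let $\Psi(y)$ be the coefficient of $p'_1\cdots p'_{2\nu}\otimes\omega$ in $\sigma(y)$. Then $\Ker(\sigma)\subset\Ann(\Psi)$. Let $\varphi:\Lambda U\to H^*(X)$ be given by Theorem \ref{relations}.

Define a morphism of graded algebras
$$\kappa:\Lambda V\lra\Lambda P\otimes\Lambda U,\qquad\kappa(v)=\theta^{k-w}v\in\Lambda^{k-w}P\otimes U^w\quad\text{for }v\in V^k_w.$$
Let $r\in\Lambda V$ have degree $k$ and weight $w$, and let $\overline r$ be its image in $A$. Degrees and weights are additive, so
$$\kappa(r)\in\Lambda^{k-w}P\otimes(\Lambda U)^w\qquad\text{and}\qquad(1\otimes\sigma)\kappa(r)=\theta^{k-w}\,\overline r.$$
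If $r$ is a non-zero relation, then $w>\mu$ and $\kappa(r)\in\Lambda P\otimes\Ker(\sigma)^w$. Hence $(1\otimes\varphi)\kappa(r)=0$. It follows that $(1\otimes\varphi)\kappa$ induces a morphism
$$H^*(M)\lra\Lambda P\otimes H^*(X)=H^*(E^\nu\times X).$$
If $r$ has degree $2m$ and weight $2\mu$, and $\overline r=\omega$, then $\kappa(r)=p_1\cdots p_{2\nu}\otimes y$ with $\Psi(y)=\pm(2\nu)!$. So this morphism is non-zero on $\omega$, and Proposition \ref{realize} applies.
\end{proof}

\section{Manifolds of Small Cup-Length}\label{S4}
We now show that the weights required by Theorem \ref{main} always exist when the cup-length is at most three. We then turn to highly connected manifolds.

\subsection{Existence of weights}

\begin{lem}\label{weights}
Let $M$ be a simply connected manifold of even dimension $n\geq6$ and cup-length at most three. Then $A=H^*(M)$ has a weight decomposition with top weight $6$.
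\end{lem}
\begin{proof}
The form $\langle x,y\rangle=\int_Mxy$ is non-degenerate on $\overline A=\bigoplus_{0<k<n}A^k$. The subspace $D=\overline A\cap(A^+)^2$ is isotropic, because $(A^+)^4=0$. Choose a graded subspace $R$ with $D^\perp=D\oplus R$. The form is non-degenerate on $R$, and $D$ is its own orthogonal in $R^\perp$. So $D$ has a graded isotropic complement $T$ in $R^\perp$, and $\overline A=T\oplus R\oplus D$. Assign weights as follows:
$$
\def\arraystretch{1.3}
\begin{array}{|c|c|c|c|c|}
\hline
\text{subspace}&T\oplus R^2&\bigoplus_{2<k<n-2}R^k&D\oplus R^{n-2}&A^n\\ \hline
\text{weight}&2&3&4&6\\ \hline
\end{array}
$$
Since $A^1=0$ and $n\geq6$, no weight exceeds the degree.

Let $x,y\in\overline A$ be homogeneous. If $|x|+|y|=n$, the only non-zero products pair $T$ with $D$, or $R^k$ with $R^{n-k}$. In both cases the weights add up to $6$. Suppose that $|x|+|y|<n$. If $x\in D^\perp$, then $\langle xy,z\rangle=\langle x,yz\rangle=0$ for every $z$ of complementary degree, because $yz\in D$. So $xy=0$, and the same holds if $y\in D^\perp$. The only remaining products are $T\cdot T\subset D$, which respect weights.
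\end{proof}

\subsection{A converse to the formality obstruction}

\begin{teo}\label{cup}
Let $M$ be a simply connected $2m$-manifold of cup-length at most three. The following are equivalent:
\begin{enumerate}[(1)]
\item $M$ is dominated by a smooth projective variety.
\item $M$ is dominated by a compact K\"ahler manifold.
\item $M$ is formal.
\end{enumerate}
If these conditions hold and $m\geq3$, then $M$ is dominated by $E^{m-3}\times X$ for a simply connected smooth projective threefold $X$.
\end{teo}
\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by (F1) and (F2). Assume (3). For any weight decomposition, generators have weight at least $2$, so relations have weight at least $4$. If $m\geq3$, apply Theorem \ref{main} with $\mu=3$ and the weights of Lemma \ref{weights}. If $m=2$, apply it with $\mu=2$ and weights equal to degrees. If $m=1$, then $M=\PP^1$.
\end{proof}

\subsection{Applications}
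The first application requires no bound on the cup-length.\begin{cor}\label{middle}
Let $M$ be a simply connected $2m$-manifold whose cohomology has no relations of degree $\leq m$. Then $M$ is dominated by a simply connected smooth projective variety.
\end{cor}
\begin{proof}
We may assume that $m\geq2$. The morphism $\Lambda(V^{<m})\to H^*(M)$ is bijective in degrees $<m$ and injective in degree $m$. So the generators of degree $<m$ of the minimal model are closed, and $M$ is formal by (F3). Apply Theorem \ref{main} with weights equal to degrees.
\end{proof}

\begin{cor}\label{range}
Let $k\geq2$ and $m\geq1$. If $m\leq2k-1$, every $(k-1)$-connected $2m$-manifold is dominated by a simply connected smooth projective variety. If $m\geq2k$, some $(k-1)$-connected $2m$-manifold is not dominated by any compact K\"ahler manifold.
\end{cor}
\begin{proof}
The relations of a $(k-1)$-connected manifold have degree at least $2k$, so the first assertion follows from Corollary \ref{middle}. The second follows from (F1), (F2) and (F4).
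\end{proof}

This is exactly the range of even dimensions in which Miller \cite{Mi} proved that such manifolds are formal. Taking $k=2$ and passing to universal covers, we see that every $6$-manifold with finite fundamental group is dominated by a simply connected projective threefold. There is also a version for homology classes.

\begin{cor}
Let $Z$ be a simply connected space and let $\alpha\in H_6(Z;\QQ)$. There are a simply connected smooth projective threefold $X$ and a map $f:X\to Z$ such that $f_*[X]$ is a multiple of $\alpha$ by a non-zero rational number.
\end{cor}
\begin{proof}
By Thom's theorem and surgery, a non-zero multiple of $\alpha$ is represented by a simply connected $6$-manifold (Corollary 3.2 of \cite{CL}). Apply Corollary \ref{range}.
\end{proof}

\begin{example}
Let $M$ be the connected sum of two copies of $S^2\times S^4$. Then $H^2(M)$ is a plane on which all products vanish. If a K\"ahler threefold $X$ with K\"ahler class $h$ dominates $M$, this plane is isotropic for the form $\int_Xxyh$. By the Hodge index theorem, $h^{2,0}(X)>0$. So the non-algebraic classes $e$ of Lemma \ref{block} cannot be replaced by algebraic ones.
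\end{example}

\section{Products of Surfaces}\label{S5}
In this last section we prove that the projective threefolds of Corollary \ref{range} cannot be replaced by products of curves.

\subsection{General cubic forms}
Let $V$ be a complex vector space of dimension $N$.

\begin{defi}
A symmetric trilinear form $\Phi$ on $V$ is \textit{general} if every subspace $V_0\subset V$ of codimension $3$ has the following properties.
\begin{enumerate}[(G1)]
\item If $T:V_0\to V$ is linear and $\Phi(x,x,Tx)=0$ for all $x\in V_0$, then $T=0$.
\item If $v\in V$ is non-zero, the quadratic form $\Phi(x,x,v)$ on $V_0$ is not the square of a linear form. In particular, it is non-zero.
\end{enumerate}
\end{defi}

\begin{lem}\label{general}
If $N\geq50$, the general forms contain a non-empty Zariski open subset of $S^3V^*$.
\end{lem}
\begin{proof}
Put $n=N-3\geq47$. The subspace $V_0$ depends on $3n$ parameters. We cover the forms that are not general by finitely many families of affine subspaces, such that in each family the codimension exceeds the number of parameters.

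The failure of (G2) is witnessed by $V_0$, $v$ and a linear form on $V_0$, which give $5n+3$ parameters. Multiplication by $v$ embeds $S^2V_0$ in $S^3V$. So there are $\binom{n+1}2>5n+3$ independent conditions on $\Phi$.

The failure of (G1) means that $\Phi$ vanishes on the image of the linear map $D_T:S^3V_0\to S^3V$ given by $x^3\mapsto x^2\cdot Tx$, for some $T\neq0$. Suppose that $v_1,\dots,v_s\in V_0$ are such that $v_1,\dots,v_s,Tv_1,\dots,Tv_s$ are linearly independent, with span $L$. Choose $V_1\subset V_0$ of dimension $n-2s$ with $V_1\cap L=0$. For $y\in S^2V_1$ we have $3D_T(v_iy)\equiv(Tv_i)\,y$ modulo the ideal generated by $v_1,\dots,v_s$. Hence
$$\mathrm{rank}(D_T)\geq s\binom{n-2s+1}2.$$
Let $s(T)$ be the largest such $s$. There are three cases.

If $s(T)\geq3$, there are at least $3\binom{n-5}2$ conditions and at most $3n+nN=n^2+6n$ parameters.

If $s(T)\in\{1,2\}$, there are at least $\binom{n-1}2$ conditions. Take $s=s(T)$. By maximality, $Tv\in\CC v+L$ for all $v\in V_0\setminus L$. So on a complement of $V_0\cap L$ in $V_0$, the map $T$ agrees modulo $L$ with a scalar $c$. Then $T-c$ has rank at most $8$, and there are at most $3n+1+8(n+N)=19n+25$ parameters.

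If $s(T)=0$, then $T$ is a non-zero scalar. There are $\binom{n+2}3$ conditions and $3n+1$ parameters.

In each case the number of conditions is the larger one for $n\geq47$.
\end{proof}

\subsection{Non-domination}

\begin{teo}\label{surfaces}
Let $M$ be a simply connected $6$-manifold with $b_2(M)\geq50$ such that the form $\Phi(x,y,z)=\int_Mxyz$ on $V=H^2(M;\CC)$ is general. Then every map from a product of closed oriented surfaces to $M$ is zero on $H^6(M)$.
\end{teo}
\begin{proof}
The sixth homology of a product of surfaces is spanned by products of points, loops and fundamental classes. Each such product involves an even number of loops, which we group into tori. It therefore suffices to show that every map $f:\Sigma_1\times\Sigma_2\times\Sigma_3\to M$ has degree zero.

Let $H_i=H^1(\Sigma_i;\CC)$, with intersection form $\langle\ ,\ \rangle$, and let $u_i$ be the orientation class of $\Sigma_i$. Indices are taken modulo $3$. Choose $V_0\subset V$ of codimension $3$ on which the coefficients of $u_1$, $u_2$ and $u_3$ in $f^*x$ vanish. For $x\in V_0$ we have
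$$f^*x=y_1+y_2+y_3,\qquad y_i\in H_i\otimes H_{i+1}.$$
Identify $\alpha\otimes\beta\in H_i\otimes H_{i+1}$ with the map $H_{i+1}\to H_i$ given by $\eta\mapsto\langle\beta,\eta\rangle\alpha$. In this way $y_i$ defines a map $Y_i$, and $Y(x)=Y_1+Y_2+Y_3$ is an endomorphism of $H=H_1\oplus H_2\oplus H_3$ depending linearly on $x$.

The component of $(f^*x)^2$ in $H_i\cdot u_{i+1}\cdot H_{i+2}$ is $2y_iy_{i+1}$, and it corresponds to $2Y_iY_{i+1}$. Also $(f^*x)^3=6y_1y_2y_3$ and $\int y_1y_2y_3=-\tr(Y_1Y_2Y_3)$. Hence
\begin{equation}\label{trace}
\deg(f)\,\Phi(x,x,x)=-2\,\tr\big(Y(x)^3\big),
\end{equation}
and the entries of $Y(x)^2=\sum_iY_iY_{i+1}$ are linear functions of $x^2\in H^4(M;\CC)$. By Poincar\'e duality, given a basis $v_1,\dots,v_N$ of $V$, there are constant endomorphisms $Z_j$ of $H$ such that
$$Y(x)^2=\sum_j\Phi(x,x,v_j)\,Z_j\qquad\text{for }x\in V_0.$$
The quadratic forms $\Phi(x,x,v_j)$ are linearly independent on $V_0$ by (G2). So each $Z_j$ lies in the algebra $\mathcal{C}$ generated by the $Y(x)$.

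Since $Y(x)$ commutes with its square, we have $\sum_j\Phi(x,x,v_j)\,[Y(x),Z_j]=0$. Applying (G1) to each entry of this identity gives $[Y(x),Z_j]=0$. Thus every $Z_j$ is central in $\mathcal{C}$.

Consider a simple composition factor of the $\mathcal{C}$-module $H$, and let $\overline Y(x)$ be the endomorphism induced on it. The $Z_j$ act on it by scalars. Hence $\overline Y(x)^2$ is the scalar $\Phi(x,x,v)$, for some fixed $v\in V$. If $v=0$, then $\overline Y(x)^3=0$. If $v\neq0$, the eigenvalues of $\overline Y(x)$ are square roots of $\Phi(x,x,v)$, so that
$$\big(\tr\,\overline Y(x)\big)^2=l^2\,\Phi(x,x,v)$$
for some integer $l$ depending on $x$. Only finitely many values of $l$ occur and $V_0$ is irreducible, so the identity holds on all of $V_0$ for one value of $l$. By (G2) this value is zero. Therefore $\tr(\overline Y(x)^3)=\Phi(x,x,v)\,\tr\,\overline Y(x)=0$.

Summing over the composition factors, the right side of (\ref{trace}) vanishes. By (G1) applied to the inclusion, $\Phi(x,x,x)$ does not vanish identically on $V_0$. Hence $\deg(f)=0$.
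\end{proof}

\subsection{Examples}
The surface semi-norm of a class $\alpha\in H_{2m}(Z;\RR)$ is the infimum of $\sum_j|c_j|\,|\chi(S_j)|$ over all expressions $\alpha=\sum_jc_j\,(f_j)_*[S_j]$, where the $S_j$ are products of $m$ surfaces. It is infinite if there is no such expression.

\begin{cor}
For every $m\geq3$ there is a simply connected smooth projective variety of dimension $m$ which is not dominated by any product of $m$ closed oriented surfaces. Its fundamental class has infinite surface semi-norm.
\end{cor}
\begin{proof}
By Lemma \ref{general} there is an integral symmetric trilinear form $\Phi$ on $\ZZ^{50}$ which is general over $\CC$. The form $6\Phi$ is also general. By Wall's classification \cite{Wa}, it is the cup form of a simply connected spin $6$-manifold $M$ with $p_1=0$. By Corollary \ref{range}, $M$ is dominated by a simply connected smooth projective threefold $X$. The composite $X\times\PP^{m-3}\to X\to M$ is non-zero on $H^6(M)$. If a product of surfaces dominated $X\times\PP^{m-3}$, it would admit a map to $M$ with the same property, contradicting Theorem \ref{surfaces}.
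\end{proof}

Together with the result of Crowley and L\"oh in degrees two and four, this shows that for $m\geq1$, the surface semi-norm in degree $2m$ vanishes on all simply connected spaces if and only if $m\leq2$.

\end{document}
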